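\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage[margin=1.4in]{geometry}
\usepackage[linktocpage=true, colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\newcommand{\p}{\mathbb{P}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\GS}{\mathsf{GS}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\res}{\upharpoonright}
\newcommand{\down}{{\downarrow}}

\begin{document}

\title[Finite and Countable Products of Lindel\"{o}f Spaces]{The Lindel\"{o}f Degree of Finite and Countable \\ Products of Lindel\"{o}f Spaces}
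\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For any $2 \le k < \omega$, we construct in \textsf{ZFC} a regular Lindel\"{o}f space whose $k$-th power has a closed discrete subset of size $\beth_{1 + \lfloor \log_2 k \rfloor}$. We prove that, relative to supercompact cardinals, it is consistent that these values are upper bounds for the Lindel\"{o}f degrees of all products of $k$ Lindel\"{o}f spaces, for all $k$ at once. In our model, a finite or countable product of Lindel\"{o}f spaces can have Lindel\"{o}f degree greater than $\beth_n$ only if it has $2^n$ factors whose pairwise products are not Lindel\"{o}f. For countable powers, \textsf{ZFC} provides closed discrete sets of every size below the first inaccessible cardinal, and it is consistent that the first weakly compact cardinal is an upper bound.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

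This article is about how the Lindel\"{o}f degree of a product of Lindel\"{o}f spaces depends on the number of factors. The \emph{Lindel\"{o}f degree} $L(X)$ of a space $X$ is the least infinite cardinal $\kappa$ such that every open cover of $X$ has a subcover of size at most $\kappa$. It is at least the size of any closed discrete subset of $X$. The square of the Sorgenfrey line has Lindel\"{o}f degree $\cc = 2^\omega$. Marun \cite{marun}, while studying the square compact cardinals of Hajnal and Juh\'{a}sz \cite{HJ}, found new Lindel\"{o}f spaces among the Aronszajn trees, and Krueger \cite{krueger} forced a Suslin tree whose topological square is not Lindel\"{o}f. Behind this work lies the old problem of how badly the Lindel\"{o}f property can fail in a product (see \cite[Section 7]{tall}).

The known upper bounds are large cardinals. The first strongly compact cardinal is one \cite{juhasz}. Bagaria and Magidor \cite{BM} lowered this to the first $\omega_1$-strongly compact cardinal, which is optimal when the number of factors is unrestricted. For finitely or countably many factors, the published examples which go beyond $\cc$ use forcing or additional axioms. Shelah \cite{shelah} obtained a square with a closed discrete set of size $\cc^+$. Gorelic \cite{gorelic1} obtained size $2^{\omega_1}$, and conjectured that this is an upper bound (see \cite[Section 1]{usuba1}). He also forced a space $X$ such that $X^2$ is Lindel\"{o}f and $L(X^3) = \cc^+$, and a space $X$ with Lindel\"{o}f finite powers such that $L(X^\omega) = \cc^+$ \cite{gorelic2}. Usuba \cite{usuba1} proved that after adding a Cohen real, the Lindel\"{o}f degrees of squares of Lindel\"{o}f spaces are unbounded below the first $\omega_1$-strongly compact cardinal, and he asked whether this is a theorem of \textsf{ZFC}. Whether \textsf{ZFC} provides any example beyond $\cc$ is Question 1.1 of \cite{usuba2}.

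Our main result gives the exact answer for each finite number of factors. For $2 \le k < \omega$, we prove in \textsf{ZFC} that there is a zero-dimensional Hausdorff Lindel\"{o}f space whose $k$-th power has a closed discrete subset of size
$$
\beth_{1 + \lfloor \log_2 k \rfloor}
$$
(Theorem 2.8). From infinitely many supercompact cardinals, we obtain a model in which, for every such $k$, no product of $k$ Lindel\"{o}f spaces has Lindel\"{o}f degree greater than this cardinal (Theorem 7.2). So the best value which \textsf{ZFC} can guarantee is $2^{\cc}$ for two or three factors, $2^{2^{\cc}}$ for four to seven factors, and so on. Each further exponential costs a doubling of the number of factors. The upper bound needs no separation axioms, and it follows from a structural statement which holds in the model for all $n \ge 1$: if a product of at most $\cc$ Lindel\"{o}f spaces has Lindel\"{o}f degree greater than $\beth_n$, then there are $2^n$ factors no two of which have a Lindel\"{o}f product.

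The same method has three other applications. First, it is consistent that $L(X^\omega) \le \cc$ whenever $X^2$ is Lindel\"{o}f (Theorem 7.3). Hence, the existence of the spaces of \cite{gorelic2} is independent of \textsf{ZFC}, relative to a supercompact cardinal. Secondly, it is consistent that the first weakly compact cardinal bounds the Lindel\"{o}f degrees of all countable products of Lindel\"{o}f spaces (Theorem 7.4). Here a large cardinal cannot be avoided as the bound, since in \textsf{ZFC} countable powers reach every cardinal below the first inaccessible (Theorem 2.8). We do not close the gap between these two cardinals. Thirdly, Gorelic's conjecture is consistent, even for cubes (Theorem 7.5).

Both halves of the main result come from one feature of binary trees: at a splitting node, a branch can go either left or right. In Section 2 we use this choice to double the number of factors while passing from $\lambda$ to $2^\lambda$. In Sections 3--6 we use generic elementary embeddings to find $n$ successive choices of this kind inside an arbitrary open cover with no small subcover, and we show that the $2^n$ outcomes need different factors. Several ingredients come from earlier work. The first difference map is used as in the stepping-up lemma of Erd\H{o}s, Hajnal, and Rado \cite{EHR}, and Bernstein sets are used as in Michael \cite{michael}. Proving the Lindel\"{o}f property by examining Cantor subtrees of the tree of nodes which are not countably covered is an argument of Usuba \cite{usuba2}. Generic embeddings were applied to Lindel\"{o}f spaces by Scheepers and Tall \cite{ST}, under the assumption that the spaces stay Lindel\"{o}f after countably closed forcing. We need no assumption of that kind.

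\bigskip

\emph{Background.} The reader should know the basics of forcing and of lifting elementary embeddings, as presented in \cite{cummings}. Forcing posets are separative and have a greatest element, and products of posets have full support. A poset is \emph{$\nu$-closed} (\emph{$\nu$-directed closed}) if descending sequences (directed sets) of size less than $\nu$ have lower bounds. A subset of a poset is \emph{open} if it is closed under extensions. We write $\down p$ for the set of extensions of $p$, and $O^\perp$ for the set of conditions with no extension in $O$. For distinct $x, y \in {}^\lambda 2$, $\Delta(x,y)$ is the least ordinal at which $x$ and $y$ differ. An \emph{increasing open cover} of a space is a $\subseteq$-increasing sequence $\langle U_n : n < \omega \rangle$ of open sets whose union is the space.

We collect the standard facts which we use.

\begin{lemma}
\leavevmode
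\begin{enumerate}
\item[(a)] Under a continuous map between compact Hausdorff spaces, the preimage of a Lindel\"{o}f subspace is Lindel\"{o}f.
\item[(b)] Suppose that $\langle y_w : w \in Z \rangle$ is a family of points in a Lindel\"{o}f space and $|Z|$ has uncountable cofinality. Then this family converges along some ultrafilter on $Z$ all of whose members have size $|Z|$.
\item[(c)] If $\nu$ is regular, $\eta = \eta^{<\nu} \ge \nu$, and $\mathbb A$ is a $\nu$-closed poset of size at most $\eta$, then $\mathbb A \times \Col(\nu,\eta)$ is forcing equivalent to $\Col(\nu,\eta)$ \emph{(}see \cite[Section 14]{cummings}\emph{)}.
\item[(d)] If $\kappa$ is weakly compact and $N \prec H(\kappa^+)$ is transitive of size $\kappa$, then there is an elementary embedding of $N$ into a transitive set with critical point $\kappa$.
\end{enumerate}
\end{lemma}

\section{Large Closed Discrete Sets in \textsf{ZFC}}

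In this section we prove the lower bounds. For an infinite set $D$, let $\beta D$ be the space of ultrafilters on $D$. We identify $D$ with the set of principal ultrafilters and let $D^* = \beta D \setminus D$. For $A \subseteq D$, $\overline A$ is the clopen set of ultrafilters containing $A$. If $f : A \to E$, then $f$ also denotes its continuous extension from $\overline A$ to $\beta E$.

\begin{definition}[Lindel\"{o}f Colorings]
A \emph{Lindel\"{o}f coloring} of $D$ with colors in $C$ is a function $c : D^* \to C$ such that for all $i \in C$, the space $X_i = \beta D \setminus c^{-1}(i)$ is Lindel\"{o}f.
\end{definition}

\begin{lemma}
If $D$ has a Lindel\"{o}f coloring with colors in a countable set $C$, then there is a zero-dimensional Hausdorff Lindel\"{o}f space $X$ such that $X^C$ has a closed discrete subset of size $|D|$.
\end{lemma}

\begin{proof}
The diagonal of $(\beta D)^C$ is closed. Since $\bigcap_i X_i = D$, its intersection with $\prod_i X_i$ is a copy of the discrete space $D$. Let $X$ be the topological sum of the spaces $X_i$. Then $\prod_i X_i$ is closed in $X^C$.
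\end{proof}

Given $X \subseteq \beta D$ and a cover $\cO$ of $X$ by open subsets of $\beta D$, call a set $A \subseteq D$ \emph{small} if countably many members of $\cO$ cover $X \cap \overline A$.

\begin{lemma}
Let $X$ and $\cO$ be as above, let $A \subseteq D$, and let $f : A \to E$. Suppose that $E \subseteq Y \subseteq \beta E$, $Y$ is Lindel\"{o}f, and for all $u \in \overline A$ such that $f(u) \in E^*$, $u \in X$ iff $f(u) \in Y$. If $f^{-1}(e)$ is small for all $e \in E$, then $A$ is small.
\end{lemma}

\begin{proof}
The set $\{ u \in \overline A : f(u) \in Y \}$ contains $X \cap \overline A$ and is Lindel\"{o}f by Lemma 1.1(a). It is covered by $\cO$ together with the clopen sets $\overline{f^{-1}(e)}$ for $e \in E$. Take a countable subcover, and replace each of these clopen sets in it by countably many members of $\cO$.
\end{proof}

Let $\lambda$ be an infinite cardinal and let $D = {}^\lambda 2$. For $b \in D$, define $\varphi_b : D \setminus \{ b \} \to \lambda \times 2$ by
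$$
\varphi_b(x) = (\Delta(x,b), \, x(\Delta(x,b))).
$$
For $u \in D^*$, let $b_u$ be the limit of $u$ in the product topology on $D$, and let $\rho(u) = \varphi_{b_u}(u)$. For each $\alpha < \lambda$, $u$-almost all $x$ agree with $b_u$ at $\alpha$. So $\rho(u)$ is non-principal.

\begin{lemma}
If $u \in D^*$, $b \in D$, and $\varphi_b(u)$ is non-principal, then $\varphi_b(u) = \rho(u)$.
\end{lemma}

\begin{proof}
We may assume that $b \ne b_u$. Let $\alpha = \Delta(b,b_u)$. For $u$-almost all $x$ we have $\Delta(x,b) \le \alpha$. Since $\varphi_b(u)$ is non-principal, for $u$-almost all $x$ we have $\Delta(x,b) < \alpha$, and hence $\varphi_b(x) = \varphi_{b_u}(x)$.
\end{proof}

A \emph{labeled tree} is a family $\langle \alpha_s : s \in {}^{<\omega} 2 \rangle$ of ordinals below $\lambda$ such that $s \subsetneq t$ implies $\alpha_s < \alpha_t$. Its \emph{side ultrafilters} are those $v \in (\lambda \times 2)^*$ which contain $\{ (\alpha_{z \res n}, 1 - z(n)) : n < \omega \}$ for some $z \in {}^\omega 2$.

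\begin{proposition}[Stepping Up]
Suppose that $d$ is a Lindel\"{o}f coloring of $\lambda \times 2$ and that for every labeled tree, $d$ is not constant on its side ultrafilters. Then $d \circ \rho$ is a Lindel\"{o}f coloring of $D = {}^\lambda 2$.
\end{proposition}

\begin{proof}
Fix a color $i$. Let $Y = \beta(\lambda \times 2) \setminus d^{-1}(i)$ and $X = D \cup \rho^{-1}(Y)$. Let $\cO$ be a cover of $X$ by open subsets of $\beta D$, and suppose for a contradiction that $D$ is not small. For $t \in {}^{<\lambda} 2$, let $[t] = \{ x \in D : t \subseteq x \}$, and call $t$ \emph{bad} if $[t]$ is not small. Initial segments of bad nodes are bad.

\underline{Claim:} Every bad node $t$ has an extension $t'$ such that $t'^\frown 0$ and $t'^\frown 1$ are bad.

\emph{Proof.} If not, then the bad extensions of $t$ form a chain. Fix $b \in D$ which extends all of them. Each non-empty fiber of $\varphi_b \res ([t] \setminus \{ b \})$ has the form $[(b \res \alpha)^\frown (1 - b(\alpha))]$ with $\alpha \ge \dom(t)$, and so is small. By Lemmas 2.3 and 2.4, $[t] \setminus \{ b \}$ is small. Hence $[t]$ is small, which is false. $\dashv_{\ \text{Claim}}$

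Using the claim, choose nodes $t_s$ for $s \in {}^{<\omega} 2$ so that for $\varepsilon < 2$, ${t_s}^\frown \varepsilon$ is bad and is an initial segment of $t_{s^\frown \varepsilon}$. The ordinals $\alpha_s = \dom(t_s)$ form a labeled tree. Fix a side ultrafilter $v \in Y$, with witness $z \in {}^\omega 2$. Then $v$ is the image of a non-principal ultrafilter $v_0$ on $\omega$ under the map $n \mapsto (\alpha_{z \res n}, 1 - z(n))$.

Let $A_n = [{t_{z \res n}}^\frown (1 - z(n))]$. Since $A_n$ is not small and $\overline{A_n}$ is compact, there is some $u_n \in \overline{A_n} \setminus \bigcup \cO$. Let $u$ be the limit of $\langle u_n : n < \omega \rangle$ along $v_0$. Then $u \notin \bigcup \cO$. Fix $b \in D$ which extends every $t_{z \res n}$. The map $\varphi_b$ has constant value $(\alpha_{z \res n}, 1 - z(n))$ on $A_n$, so $\varphi_b(u) = v$. Therefore $u$ is non-principal, and $\rho(u) = v \in Y$ by Lemma 2.4. So $u \in X$, contradicting that $\cO$ covers $X$.
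\end{proof}

Each $v \in \beta(\lambda \times 2)$ is determined by its projections $v' \in \beta \lambda$ and $\varepsilon(v) \in 2$.

\begin{corollary}[Doubling]
If $\lambda$ has a Lindel\"{o}f coloring $c$ with colors in $C$, then ${}^\lambda 2$ has a Lindel\"{o}f coloring with colors in $C \times 2$.
\end{corollary}

\begin{proof}
Let $d(v) = (c(v'),\varepsilon(v))$. The complement of a color class of $d$ is the topological sum of $\beta \lambda$ and the complement of a color class of $c$, so it is Lindel\"{o}f. In any labeled tree, the two constant branches give side ultrafilters with different values of $\varepsilon$. Now apply Proposition 2.5.
\end{proof}

Starting from one color on $\omega$, this gives $2^n$ colors on a set of size $\beth_n$. To get the optimal result, we have to gain one exponential at the start.

\begin{lemma}
The set ${}^{\cc} 2$ has a Lindel\"{o}f coloring with two colors.
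\end{lemma}

\begin{proof}
Let $\langle r_\alpha : \alpha < \cc \rangle$ list $[0,1]$ without repetitions, and let $r : \beta(\cc \times 2) \to [0,1]$ be the continuous extension of $(\alpha,\varepsilon) \mapsto r_\alpha$. Fix $g : [0,1] \to 2$ which takes both values on every uncountable closed set. For $v \in (\cc \times 2)^*$, let
$$
d(v) = g(r(v)) + \varepsilon(v) \pmod 2.
$$
On each of the two copies of $\beta \cc$, the complement of a color class of $d$ consists of the principal ultrafilters together with $r^{-1}(B)$, where $B$ is a fiber of $g$. Given an open cover, countably many of its members cover $r^{-1}(B)$ by Lemma 1.1(a). The image under $r$ of the complement of their union is closed and misses $B$, so it is countable. Thus only countably many principal ultrafilters are left uncovered. This shows that $d$ is a Lindel\"{o}f coloring.

Consider a labeled tree, and write $r_s$ for $r_{\alpha_s}$. For $\varepsilon < 2$, let $E_\varepsilon$ be the set of $x \in [0,1]$ such that for some $z \in {}^\omega 2$, $x$ is the limit of an infinite subsequence of $\langle r_{z \res n} : z(n) = \varepsilon \rangle$. Each $x \in E_\varepsilon$ yields a side ultrafilter with color $g(x) + 1 - \varepsilon$. The set $E_0$ is analytic. So if it is uncountable, then it contains a perfect set and both colors occur.

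Suppose that $E_0$ is countable. For every $z$ with infinitely many zeros, the sequence $\langle r_{z \res n} : n < \omega \rangle$ has a cluster point in $E_0$. By the Baire category theorem, there are $x \in E_0$ and $s \in {}^{<\omega} 2$ such that the branches $z$ for which $x$ is a cluster point are dense above $s$. So every $t \supseteq s$ has extensions $t'$ with $r_{t'}$ arbitrarily close to $x$. Build a branch which passes through such nodes, closer and closer to $x$, and takes the value $1$ after each of them. This shows that $x \in E_0 \cap E_1$, and again both colors occur. Now apply Proposition 2.5.
\end{proof}

\begin{thm}
\leavevmode
\begin{enumerate}
\item[(a)] For every $2 \le k < \omega$, there is a zero-dimensional Hausdorff Lindel\"{o}f space $X$ such that $X^k$ has a closed discrete subset of size $\beth_{1 + \lfloor \log_2 k \rfloor}$.
\item[(b)] Let $\kappa$ be an infinite cardinal such that no cardinal less than or equal to $\kappa$ is strongly inaccessible. Then there is a zero-dimensional Hausdorff Lindel\"{o}f space $X$ such that $X^\omega$ has a closed discrete subset of size $\kappa$.
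\end{enumerate}
\end{thm}

\begin{proof}
(a) By Lemma 2.7 and Corollary 2.6, for all $m \ge 1$, $\beth_{m+1}$ has a Lindel\"{o}f coloring with $2^m$ colors. Let $m = \lfloor \log_2 k \rfloor$. We may regard this as a coloring with $k$ colors, some of them unused. Apply Lemma 2.2.

(b) We show by induction that $\kappa$ has a Lindel\"{o}f coloring with colors in $\omega$. For $\kappa = \omega$, use a constant function. If $\kappa \le 2^\lambda$ for some infinite $\lambda < \kappa$, then apply Corollary 2.6 and restrict the coloring to a subset of size $\kappa$. Otherwise $\kappa$ is singular. Fix a surjection $f : \kappa \to \mathrm{cf}(\kappa)$ whose fibers are infinite and of size less than $\kappa$. Fix Lindel\"{o}f colorings of $\mathrm{cf}(\kappa)$ and of each fiber. Give $u \in \kappa^*$ the color of $f(u)$ if $f(u)$ is non-principal, and otherwise its color in the fiber on which it concentrates. This is a Lindel\"{o}f coloring by Lemma 2.3.
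\end{proof}

\section{Generic Supercompactness}

We derive all of our upper bounds from instances of the following principle. It is a version of the indestructible generic supercompactness used in \cite{CFM}. The two propositions in this section are variations of known arguments, and we prove them in the form which we need.

\begin{definition}
Let $\nu \le \lambda$ be regular uncountable cardinals. The statement $\GS(\lambda,\nu)$ says that for every $\nu$-directed closed poset $\rr$ and every regular $\chi > \lambda$ with $\rr \in H(\chi)$, there is a $\nu$-directed closed poset $\q$ such that, whenever $H \times K$ is generic for $\rr \times \q$, in $V[H \times K]$ there are a transitive set $M$ and an elementary embedding $j : H(\chi)^V \to M$ satisfying:
\begin{enumerate}
\item the critical point of $j$ is $\lambda$;
\item $H \in M$;
\item for every transitive $a \in H(\chi)^V$, $j \res a \in M$ and $M \models |a| < j(\lambda)$.
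\end{enumerate}
\end{definition}

By (3), $H(\chi)^V \subseteq M$. So by (2), $M$ contains the interpretation by $H$ of every $\rr$-name in $H(\chi)^V$.

\begin{proposition}
Let $\nu$ be regular and uncountable and let $\kappa > \nu$ be supercompact. Suppose that $G$ is generic for $\Col(\nu, < \! \kappa)$ and $F$ is generic over $V[G]$ for a $\kappa$-directed closed poset $\mathbb F$. Then $\GS(\kappa,\nu)$ holds in $V[G][F]$.
\end{proposition}

\begin{proof}
Let $\rr$ and $\chi$ be given in $V' = V[G][F]$, and let $H$ be generic for $\rr$. In $V$, fix $\theta = \theta^{<\nu} > \chi$ so large that $\mathbb F * \dot \rr$ and $H(\chi)^{V'}$ have names of hereditary size less than $\theta$. Let $j : V \to N$ witness that $\kappa$ is $\theta$-supercompact. Let $\mathbb C = \Col(\nu,[\kappa,j(\kappa)))$. By Lemma 1.1(c), in $N[G]$ the poset $\mathbb C$ is equivalent to $(\mathbb F * \dot \rr) \times \mathbb C$. So forcing with $\mathbb C$ over $V'[H]$ gives an $N$-generic filter $G^* \supseteq G$ on $\Col(\nu, < \! j(\kappa))$ with $F, H \in N[G^*]$. Lift $j$ to $j : V[G] \to N[G^*]$.

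In $N[G^*]$, $j[F]$ is a directed subset of $j(\mathbb F)$ of size less than $j(\kappa)$, so it has a lower bound. Force with $j(\mathbb F)$ below this bound to get $F^*$, and lift $j$ to $j : V' \to N[G^*][F^*]$. For transitive $a \in H(\chi)^{V'}$, the map $j \res a$ can be computed from $G * F$, $G^* * F^*$, and the restriction of $j$ to the transitive closure of a name for $a$. That restriction is in $N$. It follows that $j \res H(\chi)^{V'}$ and $M = j(H(\chi)^{V'})$ satisfy (1)--(3).

No new sequences of ordinals of length less than $\nu$ have been added, so $N[G^*]$ is closed under such sequences. Hence the two-step forcing which we used over $V'[H]$ is $\nu$-closed. By Lemma 1.1(c), for large enough $\eta = \eta^{<\nu}$, forcing over $V'[H]$ with $\q = \Col(\nu,\eta)$ adds a generic filter for it. This poset $\q$ belongs to $V'$ and is as required.
\end{proof}

A weakly compact cardinal $\kappa$ is \emph{indestructible} if it is still weakly compact after any $\kappa$-closed forcing. Generic embeddings associated with such cardinals were studied by Fuchs \cite{fuchs2}.

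\begin{proposition}
If $\kappa$ is indestructibly weakly compact, then $\GS(\kappa,\kappa)$ holds.
\end{proposition}

\begin{proof}
Given $\rr$ and $\chi$, let $B = H(\chi)^V$ and $\q = \Col(\kappa,|B|)$. Work in $V[H \times K]$. Here $\kappa$ is weakly compact, $|B| = \kappa$, and $B$ is closed under sequences of length less than $\kappa$. Fix a transitive $N \prec H(\kappa^+)$ of size $\kappa$ which contains $B$, $H$, and a surjection $e : \kappa \to B$. Let $j : N \to N'$ be as in Lemma 1.1(d), and let $M = j(B)$. Then $j \res B : B \to M$ is elementary.

Each element of $N$ is coded by a set $A \subseteq \kappa$ in $N$, and $A = j(A) \cap \kappa$. So $N \subseteq N'$. Also, $j \res B = \{ (e(\alpha), j(e)(\alpha)) : \alpha < \kappa \} \in N'$. By elementarity, $M$ contains each of its subsets which lies in $N'$ and has size at most $\kappa$ there. By $\in$-induction it follows that $B \subseteq M$. In turn, $M$ contains $H$, and for each non-empty $a \in B$ it contains $j \res a$ and a surjection from $\kappa$ onto $a$.
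\end{proof}

\section{Open Ultrafilters and Towers}

We now describe the objects which we extract from generic embeddings. The first of them converts an open cover with no small subcover into a closed forcing poset.

\begin{definition}[Systems of Ideals]
Let $\cO$ be a cover of a set $X$ and let $\p$ be a poset. A \emph{$\lambda$-complete system of ideals for $\cO$ on $\p$} is a family $\langle \I_p : p \in \p \rangle$ such that:
\begin{enumerate}
\item each $\I_p$ is a proper $\lambda$-complete ideal on $X$ with $\cO \subseteq \I_p$;
\item $q \le p$ implies that $\I_p \subseteq \I_q$;
\item if $A \subseteq X$ and $A \notin \I_p$, then $X \setminus A \in \I_q$ for some $q \le p$.
\end{enumerate}
\end{definition}

\begin{lemma}
Assume $\GS(\lambda,\nu)$. If $\cO$ has no subcover of size less than $\lambda$, then there is a $\lambda$-complete system of ideals for $\cO$ on some $\nu$-directed closed poset.
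\end{lemma}

\begin{proof}
Apply $\GS(\lambda,\nu)$ to the trivial poset and a large $\chi$, and let $\p$ be the resulting poset. In a generic extension by $\p$, $j[\cO]$ belongs to $M$ and has size less than $j(\lambda)$ there. So some $x \in j(X)$ lies in no member of $j[\cO]$. The family $\mathcal U$ of sets $A \subseteq X$ in $V$ such that $x \in j(A)$ is an ultrafilter on $\mathcal P(X)^V$. It is disjoint from $\cO$ and is closed under intersections of sequences in $V$ of length less than $\lambda$. Fix a name $\dot{\mathcal U}$ which is forced to have these properties, and let $\I_p = \{ A \subseteq X : p \Vdash A \notin \dot{\mathcal U} \}$.
\end{proof}

\begin{definition}[Open Ultrafilters]
Let $\p \in V$ be a poset. In an outer model of $V$, an \emph{open $V$-ultrafilter on $\p$} is a family $\W \subseteq V$ of non-empty open subsets of $\p$ such that:
\begin{enumerate}
\item $\W$ is closed under finite intersections and under open supersets lying in $V$;
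\item for every open $O \subseteq \p$ in $V$, either $O \in \W$ or $O^\perp \in \W$.
\end{enumerate}
It is \emph{$\lambda$-complete} if it is closed under intersections of sequences in $V$ of length less than $\lambda$.
\end{definition}

By Zorn's lemma, any family of open sets from $V$ with the finite intersection property extends to an open $V$-ultrafilter. Indeed, if a maximal filter omits $O$, then one of its members is disjoint from $O$ and so is contained in $O^\perp$.

For an open set $E \subseteq \mathbb B \times \p$ and a filter $H \subseteq \mathbb B$, let
$$
E[H] = \{ p \in \p : \exists h \in H \ (h,p) \in E \}.
$$

\begin{lemma}[Sections]
Let $H$ be $V$-generic for $\mathbb B$. Suppose that $\W$ is an open $V$-ultrafilter on $\mathbb B \times \p$ such that $\down h \times \p \in \W$ for all $h \in H$. Then $\W[H] = \{ E[H] : E \in \W \}$ is an open $V[H]$-ultrafilter on $\p$. For open $E \in V$, $E[H] \in \W[H]$ iff $E \in \W$. If $\W$ is $\lambda$-complete, then so is $\W[H]$.
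\end{lemma}

\begin{proof}
The map $E \mapsto E[H]$ preserves finite unions and finite intersections of open sets. Every open $O \subseteq \p$ in $V[H]$ has the form $E[H]$, where $E = \{ (b,p) : b \Vdash p \in \dot O \}$ for a name $\dot O$ which is forced to be open. So (1) of Definition 4.3 holds. Since $E[H]$ and $E^\perp[H]$ are disjoint and open, (2) holds as well.

Suppose that $E \in \W$ and some $h \in H$ forces that $E[\dot H]$ is empty. There is some $(b,p) \in E \cap (\down h \times \p)$, and $b$ forces that $p \in E[\dot H]$, which is a contradiction. So the members of $\W[H]$ are non-empty. If $E \notin \W$, then $E^\perp[H]$ is a member of $\W[H]$ disjoint from $E[H]$, so $E[H] \notin \W[H]$.

Finally, let $\langle O_\xi : \xi < \gamma \rangle \in V[H]$ be a sequence of members of $\W[H]$, where $\gamma < \lambda$. From a name for it we get a sequence $\langle E_\xi : \xi < \gamma \rangle \in V$ of open sets with $O_\xi = E_\xi[H]$. Each $E_\xi$ is in $\W$, and $(\bigcap_\xi E_\xi)[H] \subseteq \bigcap_\xi O_\xi$. This gives the last statement.
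\end{proof}

Let $H$ be $V$-generic for $\p$. We say that an open $V$-ultrafilter $\W$ on $\p \times \p$ is \emph{below $H$} if $\down h \times \down h \in \W$ for all $h \in H$. In that case its transpose $\W^{\mathsf T} = \{ E^{\mathsf T} : E \in \W \}$, where $E^{\mathsf T} = \{ (b,a) : (a,b) \in E \}$, is also below $H$. We call $\W[H]$ and $\W^{\mathsf T}[H]$ the two \emph{sides} of $\W$. They are open $V[H]$-ultrafilters on $\p$, and both contain $\down h$ for all $h \in H$. Informally, $\W$ describes a typical splitting of $\p$ into two conditions, and the sides describe the condition which $H$ avoids when it passes through the first one or the second one.

\begin{lemma}
Assume $\GS(\lambda,\nu)$, and let $\mathbb B$ and $\p$ be $\lambda$-directed closed. Then there is a $\nu$-directed closed poset $\p'$ such that whenever $G \times H \times H'$ is generic for $\mathbb B \times \p \times \p'$, in $V[G \times H \times H']$ there is a $\lambda$-complete open $V[G]$-ultrafilter on $\p \times \p$ which is below $H$.
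\end{lemma}

\begin{proof}
Apply $\GS(\lambda,\nu)$ to $\mathbb B \times \p$ and a large $\chi$ to get $\p'$, and let $j$ and $M$ be given in the extension. Let $\mathbb A = \mathbb B \times \p \times \p$. In $M$, the poset $j(\mathbb A)$ is $j(\lambda)$-directed closed. The directed set $j[G \times H \times H]$ and the family of all $j(E)$, for $E \in V$ dense open in $\mathbb A$, belong to $M$ and have size less than $j(\lambda)$ there. So the former has a lower bound $a^*$ which lies in every member of the latter. Let $\W_0$ be the family of open sets $E \subseteq \mathbb A$ in $V$ such that $a^* \in j(E)$. Since $E \cup E^\perp$ is always dense, $\W_0$ is an open $V$-ultrafilter. It is $\lambda$-complete, and it contains $\down g \times \down h \times \down h$ for all $g \in G$ and $h \in H$. By Lemma 4.4, $\W_0[G]$ is as required.
\end{proof}

Given posets $\p_0, \p_1, \ldots$ and a generic filter on their product, we write $H_\ell$ for its projection to $\p_\ell$ and $V_\ell$ for $V[H_0 \times \cdots \times H_{\ell-1}]$. So $V_0 = V$.

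\begin{definition}[Towers]
Let $\mu \ge \cc$ be regular and let $1 \le \alpha \le \omega$, where $\mu \ge \omega_2$ if $\alpha > 1$. A \emph{$\mu$-tower of height $\alpha$} consists of $\mu$-directed closed posets $\p_\ell$ for $\ell < 1 + \alpha$, together with $(\p_0 \times \cdots \times \p_{\ell+1})$-names $\dot \W_\ell$ for $\ell < \alpha$, such that:
\begin{enumerate}
\item it is forced that $\dot \W_\ell$ is an open $V_\ell$-ultrafilter on $\p_\ell \times \p_\ell$ which is below $H_\ell$;
\item if $\ell + 1 < \alpha$, then $\p_\ell$ is $\mu^+$-closed and $\dot \W_\ell$ is forced to be $\mu^+$-complete.
\end{enumerate}
We write $\G^\ell_0$ and $\G^\ell_1$ for the two sides of $\W_\ell$.
\end{definition}

Thus $\G^\ell_\varepsilon$ is an open $V_{\ell+1}$-ultrafilter on $\p_\ell$, and in $V_{\ell+1}$ it has a $\p_{\ell+1}$-name $\dot \G^\ell_\varepsilon$. In a tower of finite height, the last ultrafilter is not required to be complete.

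\section{Obstructions and Sparse Sequences}

A cover of a product with no small subcover has to be explained by the factors. The next definition and lemma make this precise.

\begin{definition}[Obstructions]
Let $X = \prod_{i \in I} X_i$, with projections $\pi_i$, and let $\J$ be an ideal on $X$. An index $i \in I$ is an \emph{obstruction} for $\J$ if there is an increasing open cover $\langle U_n : n < \omega \rangle$ of $X_i$ such that $X \setminus \pi_i^{-1}(U_n) \notin \J$ for all $n < \omega$.
\end{definition}

\begin{lemma}
Suppose that each $X_i$ is Lindel\"{o}f and $\J$ is a proper ideal on $X$ which contains an open cover of $X$. Then $\J$ has an obstruction. If $\J$ is a $\sigma$-ideal, then it has at least two.
\end{lemma}

\begin{proof}
Let $u$ be an ultrafilter on $X$ disjoint from $\J$. Then $u$ does not converge, so for some $i$, $\pi_i(u)$ does not converge. The open sets which are not in $\pi_i(u)$ cover $X_i$. Taking finite unions from a countable subcover shows that $i$ is an obstruction.

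Now suppose that $\J$ is a $\sigma$-ideal. Since $X_i$ is Lindel\"{o}f, there is a point $y \in X_i$ such that $\pi_i^{-1}(U) \notin \J$ for every neighborhood $U$ of $y$. So there is an ultrafilter $u'$ disjoint from $\J$ such that $\pi_i(u')$ converges to $y$. The previous paragraph applied to $u'$ gives an obstruction different from $i$.
\end{proof}

For the rest of this section and for Section 6, we fix the following objects:
\begin{itemize}
\item a $\mu$-tower of height $\alpha$, with $\rr$ the product of its posets;
\item a product $X = \prod_{i \in I} X_i$ of Lindel\"{o}f spaces, where $I \le \mu$ is an ordinal, and an open cover $\cO$ of $X$;
\item a $\mu^+$-complete system of ideals $\langle \I_p : p \in \p_0 \rangle$ for $\cO$ on $\p_0$;
\item a regular $\chi$ which is large relative to these objects, and a $\mu$-directed closed poset $\q$ such that $\rr \times \q$ adds an embedding as in Definition 3.1 with critical point greater than $\mu$;
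\item a generic filter $H \times K$ on $\rr \times \q$, and such an embedding $j : H(\chi)^V \to M$ in $V^* = V[H \times K]$.
\end{itemize}
The poset $\rr \times \q$ is $\mu$-closed, so all of the models $V_\ell$ and $V^*$ have the same reals as $V$.

Our goal is to define an ideal on $j(X)$ for each $\sigma \in {}^\alpha 2$. We first move from subsets of $j(X)$ to open subsets of $\p_0$, and from there up the tower. For $A \subseteq j(X)$ in $M$, let
$$
\partial A = \{ p \in \p_0 : A \notin j(\I_q) \text{ for all } q \le p \}.
$$
For $\ell < \alpha$, $\varepsilon < 2$, and an open set $S \subseteq \p_\ell$ in $V^*$, let $\partial^\ell_\varepsilon S$ be the set of $p \in \p_{\ell+1}$ with the following property: $S$ meets every open set $O \subseteq \p_\ell$ in $V_{\ell+1}$ for which some $q \le p$ forces over $V_{\ell+1}$ that $O \in \dot \G^\ell_\varepsilon$. The sets $\partial A$ and $\partial^\ell_\varepsilon S$ are open.

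Say that a family of open sets \emph{covers $S$ densely} if every open set which meets $S$ meets some member of the family.

\begin{lemma}
\leavevmode
\begin{enumerate}
\item[(a)] $\partial j(X) = \p_0$, and $\partial A = \emptyset$ for all $A \in j(\cO)$.
\item[(b)] If $\langle A_n : n < \omega \rangle \in M$ and $A \subseteq \bigcup_n A_n$ is in $M$, then $\{ \partial A_n : n < \omega \}$ covers $\partial A$ densely.
\item[(c)] $\partial^\ell_\varepsilon \p_\ell = \p_{\ell+1}$. If $\{ S', S'' \}$ covers $S$ densely, then $\{ \partial^\ell_\varepsilon S', \partial^\ell_\varepsilon S'' \}$ covers $\partial^\ell_\varepsilon S$ densely.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) holds by elementarity. For (b), suppose that $p \in \partial A$ has no extension in any $\partial A_n$. Build a descending sequence $\langle p_n : n < \omega \rangle$ below $p$ with $A_n \in j(\I_{p_n})$. This sequence is in $V$, so it has a lower bound $q$. Every $A_n$ is in $j(\I_q)$, and therefore so is $A$. This contradicts that $p \in \partial A$.

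The first part of (c) holds because members of $\dot \G^\ell_\varepsilon$ are forced to be non-empty. For the second part, suppose that $p \in \partial^\ell_\varepsilon S$ has no extension in $\partial^\ell_\varepsilon S' \cup \partial^\ell_\varepsilon S''$. Extending twice, we find $q \le p$ and open sets $O', O'' \in V_{\ell+1}$ such that $q$ forces both into $\dot \G^\ell_\varepsilon$, $O' \cap S' = \emptyset$, and $O'' \cap S'' = \emptyset$. Then $q$ forces $O' \cap O''$ into $\dot \G^\ell_\varepsilon$. But $O' \cap O''$ misses $S' \cup S''$, and hence misses $S$, which is a contradiction.
\end{proof}

\begin{definition}[Large Sets]
Let $\sigma \in {}^\alpha 2$ and let $S \subseteq \p_0$ be an open set in $V^*$. Define $S^{\sigma,0} = S$ and $S^{\sigma,\ell+1} = \partial^\ell_{\sigma(\ell)} S^{\sigma,\ell}$. We say that $S$ is \emph{$\sigma$-large} if for all $\ell < \alpha$, $S^{\sigma,\ell}$ meets every member of $\G^\ell_{\sigma(\ell)}$. Let $\J_\sigma$ be the family of sets $A \subseteq j(X)$ in $M$ such that $\partial A$ is not $\sigma$-large.
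\end{definition}

\begin{lemma}
For every $\sigma \in {}^\alpha 2$, $\J_\sigma \in M$, and in $M$ it is a proper ideal on $j(X)$ which contains $j(\cO)$. If $\alpha = 1$ and $\W_0$ is $\omega_1$-complete, then $\J_\sigma$ is a $\sigma$-ideal in $M$.
\end{lemma}

\begin{proof}
The map $p \mapsto j(\I_p)$ is in $M$ because $j \res \p_0 \in M$. The other parameters in the definition are the ultrafilters $\G^\ell_\varepsilon$ and the relations ``$q$ forces that $O \in \dot \G^\ell_\varepsilon$''. The sequence of these parameters has an $\rr$-name in $H(\chi)^V$, so it is in $M$. Hence $\J_\sigma \in M$.

For $\ell < \alpha$, let $\mathcal N_\ell$ be the family of $A$ such that $(\partial A)^{\sigma,\ell}$ misses some member of $\G^\ell_{\sigma(\ell)}$. By Lemma 5.3, each $\mathcal N_\ell$ is closed under subsets and finite unions and does not contain $j(X)$, and $j(\cO) \subseteq \mathcal N_0$. Since $\J_\sigma = \bigcup_\ell \mathcal N_\ell$, it suffices to show that $\mathcal N_\ell \subseteq \mathcal N_{\ell+1}$ when $\ell + 1 < \alpha$. Suppose that $O \in \G^\ell_{\sigma(\ell)}$ misses $(\partial A)^{\sigma,\ell}$. Some $h \in H_{\ell+1}$ forces that $O \in \dot \G^\ell_{\sigma(\ell)}$. Then $\down h$ misses $(\partial A)^{\sigma,\ell+1}$, and $\down h \in \G^{\ell+1}_{\sigma(\ell+1)}$.

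For the last statement, countable sequences of elements of $V_1$ lie in $V_1$. So by Lemma 4.4, $\G^0_{\sigma(0)}$ is closed under countable intersections. Now use Lemma 5.3(b).
\end{proof}

By elementarity, Lemma 5.2 holds in $M$. So each $\J_\sigma$ has an obstruction in $j(I) = I$. The next notion records what an obstruction tells us about the ground model.

\begin{definition}[Sparse Sequences]
Let $\pi : X \to Y$ be a map in $V$ into a space $Y$. A sequence $\langle S_n : n < \omega \rangle \in V^*$ of open subsets of $\p_0$ is \emph{$\pi$-sparse} if the following holds. Whenever $\langle (p_\xi,n_\xi) : \xi < \gamma \rangle \in V$, $\gamma \le \mu$, and $p_\xi \in S_{n_\xi}$ for all $\xi$, there exist in $V$ an increasing open cover $\langle U_n : n < \omega \rangle$ of $Y$ and conditions $q_\xi \le p_\xi$ such that $\pi^{-1}(U_{n_\xi}) \in \I_{q_\xi}$ for all $\xi < \gamma$.
\end{definition}

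\begin{lemma}
Let $\pi : X \to Y$ be in $H(\chi)^V$, and let $\langle U_n : n < \omega \rangle \in M$ be an increasing open cover of $j(Y)$. Then the sets $S_n = \partial(j(X) \setminus j(\pi)^{-1}(U_n))$ form a $\pi$-sparse sequence.
\end{lemma}

\begin{proof}
Let $\langle (p_\xi,n_\xi) : \xi < \gamma \rangle$ be given. Since $\gamma$ is below the critical point, $j$ maps this sequence to $\langle (j(p_\xi),n_\xi) : \xi < \gamma \rangle$. For each $\xi$, the complement of $j(\pi)^{-1}(U_{n_\xi})$ is not in $j(\I_{p_\xi})$. By Definition 4.1(3) in $M$, some extension of $j(p_\xi)$ in $j(\p_0)$ has $j(\pi)^{-1}(U_{n_\xi})$ in its ideal. So the required conclusion holds in $M$ for the images under $j$, and by elementarity it holds in $V$.
\end{proof}

\section{Splitting and Descent}

In this section we show that different members of ${}^\alpha 2$ have different obstructions. For $\ell < 1 + \alpha$, let $\T_\ell = (\prod_{t \ge \ell} \p_t) \times \q$. So $V^*$ is a generic extension of $V_\ell$ by $\T_\ell$, and $\T_\ell = \p_\ell \times \T_{\ell+1}$ for $\ell < \alpha$. Since $V_\ell$ has no new sequences of length less than $\mu$, $\T_\ell$ is $\mu$-closed in $V_\ell$.

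The reason for using both sides of a single ultrafilter is the following lemma.

\begin{lemma}[Splitting]
Let $\ell < \alpha$ and work in $V_\ell$. Suppose that $q \in \T_\ell$ forces that $\dot S$ is an open subset of $\p_\ell$ which meets every member of $\G^\ell_0 \cup \G^\ell_1$. Then $q$ has extensions $(a_0,r_0)$ and $(a_1,r_1)$ in $\p_\ell \times \T_{\ell+1}$ such that
$$
(a_0,r_0) \Vdash a_1 \in \dot S \quad \text{and} \quad (a_1,r_1) \Vdash a_0 \in \dot S.
$$
\end{lemma}

\begin{proof}
Write $q = (h,r)$, and define
$$
E = \{ (a,b) \in \p_\ell \times \p_\ell : a \le h \text{ and } \exists r' \le r \ (a,r') \Vdash b \in \dot S \}.
$$
This is an open set in $V_\ell$. Pass to any generic extension of $V_\ell$ by a filter containing $q$. There $S \subseteq E[H_\ell]$, so $E[H_\ell]^\perp$ misses $S$ and belongs to neither side of $\W_\ell$. Hence $E[H_\ell]$ belongs to both sides. By Lemma 4.4, $E \in \W_\ell$ and $E \in \W_\ell^{\mathsf T}$. So $E \cap E^{\mathsf T}$ is in $\W_\ell$, and in particular it is non-empty. Any $(a_0,a_1) \in E \cap E^{\mathsf T}$ is as required.
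\end{proof}

\begin{proposition}
In $V$, let $Y$ be Lindel\"{o}f and let $\pi : X \to Y$. Let $\sigma$ and $\tau$ be distinct members of ${}^\alpha 2$. Then in $V^*$ there is no $\pi$-sparse sequence whose terms are all both $\sigma$-large and $\tau$-large.
\end{proposition}

\begin{proof}
Suppose that $q^* \in H \times K$ forces that $\langle \dot S_n : n < \omega \rangle$ is such a sequence. Write $\dot S^\ell_n$ for a name for $(\dot S_n)^{\sigma,\ell}$. Over $V_\ell$ we regard it as a $\T_\ell$-name.

An \emph{$\ell$-configuration on $Z$}, where $Z \subseteq {}^\omega 2$, is a pair of families $\langle q_z : z \in {}^\omega 2 \rangle$ and $\langle p_w : w \in Z \rangle$ in $V_\ell$ such that:
\begin{itemize}
\item each $q_z \in \T_\ell$ extends the part of $q^*$ in $\T_\ell$, and each $p_w \in \p_\ell$;
\item whenever $w \in Z$ and $z \ne w$, $q_z$ forces over $V_\ell$ that $p_w \in \dot S^\ell_{\Delta(z,w)}$.
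\end{itemize}
Let $m = \Delta(\sigma,\tau)$. We build an $m$-configuration, move it down to level $0$, and use it to show that $Y$ is not Lindel\"{o}f.

\underline{Claim 1:} There is an $m$-configuration on ${}^\omega 2$.

\emph{Proof.} The set $(S_n)^{\sigma,m}$ depends only on $\sigma \res m = \tau \res m$. So $q^*$ forces that $\dot S^m_n$ meets every member of both $\G^m_0$ and $\G^m_1$. Work in $V_m$. Starting from the part of $q^*$ in $\T_m$ and using Lemma 6.1, build conditions $q_s = (a_s,r_s)$ for $s \in {}^{<\omega} 2$ such that for $\varepsilon < 2$,
$$
q_{s^\frown \varepsilon} \le q_s \quad \text{and} \quad q_{s^\frown \varepsilon} \Vdash a_{s^\frown (1 - \varepsilon)} \in \dot S^m_{|s|}.
$$
For $z \in {}^\omega 2$, let $q_z$ be a lower bound of $\langle q_{z \res n} : n < \omega \rangle$, and let $p_z$ be its coordinate in $\p_m$. If $n = \Delta(z,w)$, then $q_z$ forces that $a_{w \res (n+1)} \in \dot S^m_n$. Since $\dot S^m_n$ is forced to be open, $q_z$ forces that $p_w \in \dot S^m_n$. $\dashv_{\ \text{Claim 1}}$

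\underline{Claim 2:} Let $\ell < m$ and $|Z| = \omega_1$. If there is an $(\ell+1)$-configuration on $Z$, then there is an $\ell$-configuration on $Z$.

\emph{Proof.} Since $\ell + 1 < \alpha$, we know that $\mu \ge \omega_2$ and $\p_\ell$ is $\mu^+$-closed. Also, $\dot \G = \dot \G^\ell_{\sigma(\ell)}$ is forced to be $\mu^+$-complete by Lemma 4.4. Work in $V_{\ell+1}$, and let $\langle q_z \rangle$ and $\langle p_w \rangle$ be the given configuration. We treat the elements $w$ of $Z$ one at a time in order type $\omega_1$, extending the conditions $q_z$ as we go. We take lower bounds at limit stages and at the end, which is possible because $\T_{\ell+1}$ is $\omega_2$-closed.

Consider the stage at which $w$ is treated, and let $q_z$ denote the current conditions. For $z \ne w$, define
$$
O_z = \{ a \in \p_\ell : \exists q \le q_z \ \ q \Vdash a \in \dot S^\ell_{\Delta(z,w)} \}.
$$
This is an open set in $V_{\ell+1}$, and $q_z$ forces that $\dot S^\ell_{\Delta(z,w)}$ misses $O_z^\perp$. But $q_z$ also forces that $p_w \in \partial^\ell_{\sigma(\ell)} \dot S^\ell_{\Delta(z,w)}$. By the definition of $\partial^\ell_{\sigma(\ell)}$, no extension of $p_w$ in $\p_{\ell+1}$ forces that $O_z^\perp \in \dot \G$. So $p_w$ forces that $O_z \in \dot \G$. The family $\langle O_z : z \ne w \rangle$ is in $V_{\ell+1}$ and has size $\cc \le \mu$. Hence $p_w$ forces that its intersection is in $\dot \G$, and so this intersection is non-empty. Pick $a_w$ in it, and for each $z \ne w$ extend $q_z$ to force that $a_w \in \dot S^\ell_{\Delta(z,w)}$.

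At the end we have families $\langle q'_z : z \in {}^\omega 2 \rangle$ and $\langle a_w : w \in Z \rangle$ such that for $z \ne w$, $q'_z$ forces over $V_{\ell+1}$ that $a_w \in \dot S^\ell_{\Delta(z,w)}$. They have size at most $\mu$ and consist of elements of $V$. Since $\p_0 \times \cdots \times \p_\ell$ is $\mu^+$-closed, they belong to $V$. Fix $h \in H_\ell$ below the $\p_\ell$-coordinate of $q^*$ which forces over $V_\ell$ that they have the stated property. Then $\langle (h,q'_z) \rangle$ and $\langle a_w \rangle$ form an $\ell$-configuration. $\dashv_{\ \text{Claim 2}}$

If $m = 0$, let $Z = {}^\omega 2$. If $m > 0$, let $Z \in V$ be a set of reals of size $\omega_1$, and note that in this case $\p_0$ is $\mu^+$-closed. By the two claims, there is a $0$-configuration $\langle q_z \rangle$, $\langle p_w \rangle$ on $Z$. From now on we work in $V$.

List ${}^\omega 2$ without repetitions as $\langle z_\beta : \beta < \cc \rangle$. By recursion on $\beta < \cc$, we define descending sequences $\langle p^\beta_w : \beta < \cc \rangle$ in $\p_0$ for $w \in Z$, and increasing open covers $\langle U^\beta_n : n < \omega \rangle$ of $Y$. Let $p^0_w = p_w$, and take lower bounds at limit stages, using that $\cc \le \mu$. Given the conditions $p^\beta_w$, we know that $q_{z_\beta}$ forces that $p^\beta_w \in \dot S_{\Delta(z_\beta,w)}$ for all $w \in Z \setminus \{ z_\beta \}$. It also forces that $\langle \dot S_n : n < \omega \rangle$ is $\pi$-sparse. So there are an increasing open cover $\langle U^\beta_n : n < \omega \rangle$ and conditions $p^{\beta+1}_w \le p^\beta_w$ such that for all $w \in Z \setminus \{ z_\beta \}$, the set
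$$
B^\beta_w = \pi^{-1}\bigl(U^\beta_{\Delta(z_\beta,w)}\bigr)
$$
belongs to $\I_{p^{\beta+1}_w}$.

Next we choose points $x_w \in X$ for $w \in Z$, using that the ideals $\I_p$ are proper and $\mu^+$-complete.

\emph{Case 1:} $m = 0$. Let $w = z_\gamma$. For all $\beta < \gamma$, $B^\beta_w \in \I_{p^\gamma_w}$. Pick $x_w$ outside of all of these sets.

\emph{Case 2:} $m > 0$. Let $p$ be a lower bound of $\langle p^\beta_w : \beta < \cc \rangle$. For all $\beta$ with $z_\beta \ne w$, $B^\beta_w \in \I_p$. Pick $x_w$ outside of all of these sets.

In either case, for each $\beta < \cc$ there are fewer than $|Z|$ many $w \in Z \setminus \{ z_\beta \}$ with $x_w \in B^\beta_w$.

By Lemma 1.1(b), fix an ultrafilter $u$ on $Z$ whose members have size $|Z|$, along which $\langle \pi(x_w) : w \in Z \rangle$ converges to some $y \in Y$. Let $z_\beta$ be the limit of $u$ in the Cantor space, and fix $n$ such that $y \in U^\beta_n$. For $u$-almost all $w$, we have that $w \ne z_\beta$, $\Delta(z_\beta,w) \ge n$, and $\pi(x_w) \in U^\beta_n$. Since the cover is increasing, $x_w \in B^\beta_w$ for all such $w$. There are $|Z|$ many of them, which is a contradiction.
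\end{proof}

\begin{corollary}
Let $\sigma$ and $\tau$ be distinct members of ${}^\alpha 2$. Suppose that in $M$, $i$ is an obstruction for $\J_\sigma$ and $i'$ is an obstruction for $\J_\tau$. Then $i \ne i'$, and in $V$ the space $X_i \times X_{i'}$ is not Lindel\"{o}f.
\end{corollary}

\begin{proof}
Let $Y$ be $X_i$ if $i = i'$ and $X_i \times X_{i'}$ otherwise, and let $\pi : X \to Y$ be the projection. It suffices to show that $Y$ is not Lindel\"{o}f. Note that $j$ fixes $i$ and $i'$. Let $\langle U_n \rangle$ and $\langle U'_n \rangle$ be covers in $M$ which witness that $i$ and $i'$ are obstructions. Let $U''_n$ be $U_n \cap U'_n$ if $i = i'$ and $U_n \times U'_n$ otherwise. These sets form an increasing open cover of $j(Y)$, and $j(X) \setminus j(\pi)^{-1}(U''_n)$ belongs to neither $\J_\sigma$ nor $\J_\tau$. By Lemma 5.7, we get a $\pi$-sparse sequence whose terms are both $\sigma$-large and $\tau$-large. By Proposition 6.2, $Y$ is not Lindel\"{o}f.
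\end{proof}

\section{Consistency Results}

It remains to build towers. The height which is available depends on how closed the first poset is.

\begin{thm}
Let $\mu \ge \cc$ be regular and let $1 \le n < \omega$, where $\mu \ge \omega_2$ if $n > 1$. Assume $\GS(\mu^{+(t+1)},\mu^{+t})$ for all $t < n$. Suppose that $X = \prod_{i \in I} X_i$ is a product of at most $\mu$ Lindel\"{o}f spaces and $L(X) > \mu^{+(n-1)}$. Then there is a set $J \subseteq I$ of size $2^n$ such that for all distinct $i, i' \in J$, $X_i \times X_{i'}$ is not Lindel\"{o}f.
\end{thm}

\begin{proof}
For $\ell < n$, let $\lambda_\ell = \mu^{+(n-1-\ell)}$. Fix an open cover $\cO$ with no subcover of size at most $\lambda_0$. By Lemma 4.2 and $\GS(\lambda_0^+,\lambda_0)$, there is a $\mu^+$-complete system of ideals for $\cO$ on a $\lambda_0$-directed closed poset $\p_0$.

Suppose that $\ell + 1 < n$ and that for each $t \le \ell$ we have defined a $\lambda_t$-directed closed poset $\p_t$. Apply Lemma 4.5, using $\GS(\lambda_\ell,\lambda_{\ell+1})$, to $\mathbb B = \prod_{t < \ell} \p_t$ and $\p_\ell$. This gives a $\lambda_{\ell+1}$-directed closed poset $\p_{\ell+1}$ and a name $\dot \W_\ell$ for a $\lambda_\ell$-complete open $V_\ell$-ultrafilter below $H_\ell$. Note that $\lambda_\ell \ge \mu^+$. Finally, let $\p_n$ be trivial, and let $\dot \W_{n-1}$ name any open $V_{n-1}$-ultrafilter on $\p_{n-1} \times \p_{n-1}$ below $H_{n-1}$. Such an ultrafilter exists in $V_n$ by Zorn's lemma.

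This is a $\mu$-tower of height $n$. Applying $\GS(\mu^+,\mu)$ to the product of its posets, we obtain the remaining objects fixed in Section 5. By Lemmas 5.2 and 5.5, for each $\sigma \in {}^n 2$ there is an obstruction $i_\sigma$ for $\J_\sigma$. The finite set $J = \{ i_\sigma : \sigma \in {}^n 2 \}$ is in $V$, and it is as required by Corollary 6.3.
\end{proof}

\begin{thm}
Assume that there are infinitely many supercompact cardinals. Then in some generic extension the following statements hold.
\begin{enumerate}
\item[(a)] For all $1 \le n < \omega$, if a product of at most $\cc$ Lindel\"{o}f spaces has Lindel\"{o}f degree greater than $\beth_n$, then it has $2^n$ factors whose pairwise products are not Lindel\"{o}f.
\item[(b)] For all $2 \le k < \omega$, the largest Lindel\"{o}f degree of a product of $k$ Lindel\"{o}f spaces is exactly $\beth_{1 + \lfloor \log_2 k \rfloor}$. This value is attained by the $k$-th power of a regular Lindel\"{o}f space.
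\end{enumerate}
\end{thm}

\begin{proof}
Let $\langle \kappa_n : n < \omega \rangle$ be an increasing sequence of supercompact cardinals. Forcing with a poset of size less than $\kappa_0$ if necessary, we may assume that $\cc = \omega_2$. Let $\nu_0 = \omega_2$ and $\nu_{n+1} = \kappa_n$. Force with the full support iteration of length $\omega$ which uses $\Col(\nu_n, < \! \kappa_n)$ at stage $n$. The part before stage $n$ has size less than $\kappa_n$, so it preserves the supercompactness of $\kappa_n$. The part after stage $n$ is $\kappa_n$-directed closed. By Proposition 3.2, $\GS(\kappa_n,\nu_n)$ holds in the final model for all $n$.

In this model, $\cc = \omega_2$ and $2^{\nu_n} = \kappa_n = \nu_n^+$ for all $n$. So with $\mu = \cc$, we have $\beth_n = \mu^{+(n-1)}$ for all $n \ge 1$, and (a) follows from Theorem 7.1. For (b), let $n = 1 + \lfloor \log_2 k \rfloor$. Since $k < 2^n$, (a) shows that $\beth_n$ is an upper bound. It is attained by Theorem 2.8(a).
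\end{proof}

The case $n = 1$ needs only one large cardinal.

\begin{thm}
After collapsing a supercompact cardinal $\kappa$ with $\Col(\omega_1, < \! \kappa)$, \textsf{CH} holds and every space $X$ such that $X^2$ is Lindel\"{o}f satisfies $L(X^\omega) \le \cc$.
\end{thm}

\begin{proof}
By Proposition 3.2, $\GS(\omega_2,\omega_1)$ holds. Apply Theorem 7.1 with $\mu = \omega_1$ and $n = 1$.
\end{proof}

For countable products we need a tower of infinite height, and therefore a single cardinal which can be used at every level. We rely on the following theorem of Fuchs \cite{fuchs1}: if a supercompact cardinal is consistent, then it is consistent that the first weakly compact cardinal is indestructible.

\begin{thm}
If $\kappa$ is indestructibly weakly compact, then every open cover of a countable product of Lindel\"{o}f spaces has a subcover of size less than $\kappa$. Hence it is consistent, relative to a supercompact cardinal, that the first weakly compact cardinal exists and bounds the Lindel\"{o}f degrees of all such products.
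\end{thm}

\begin{proof}
By Proposition 3.3, $\GS(\kappa,\kappa)$ holds. Let $\mu = \cc^+$. Suppose that $\cO$ is an open cover of such a product with no subcover of size less than $\kappa$. By Lemma 4.2, there is a $\kappa$-complete system of ideals for $\cO$ on a $\kappa$-directed closed poset $\p_0$. Applying Lemma 4.5 repeatedly, extend $\p_0$ to a $\mu$-tower of height $\omega$ whose posets are $\kappa$-directed closed. Their product is $\kappa$-directed closed, so one more application of $\GS(\kappa,\kappa)$ gives the remaining objects fixed in Section 5. By Lemmas 5.2 and 5.5, each $\J_\sigma$ for $\sigma \in {}^\omega 2$ has an obstruction. By Corollary 6.3, these obstructions are pairwise distinct. This is impossible, since in $V^*$ the index set is countable and ${}^\omega 2$ is not.
\end{proof}

In the model of Theorem 7.2 we have $2^{\omega_1} < 2^{\cc}$, so Gorelic's conjecture fails there. For at most three factors we can avoid Claim 2 of Proposition 6.2, which is the only place where we needed $\mu \ge \omega_2$.

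\begin{thm}
Assume that there are two supercompact cardinals. Then in some generic extension \textsf{CH} holds, $2^{\omega_1} = \omega_2$, and every product of at most three Lindel\"{o}f spaces has Lindel\"{o}f degree at most $\omega_2$.
\end{thm}

\begin{proof}
Let $\kappa_0 < \kappa_1$ be supercompact and force with $\Col(\omega_1, < \! \kappa_0) * \Col(\kappa_0, < \! \kappa_1)$. The stated cardinal arithmetic holds, and by Proposition 3.2 so do $\GS(\omega_2,\omega_1)$ and $\GS(\omega_3,\omega_2)$. Let $\mu = \omega_1$. Suppose that $\cO$ is an open cover of such a product with no subcover of size at most $\omega_2$. By Lemma 4.2, there is an $\omega_3$-complete system of ideals for $\cO$ on an $\omega_2$-directed closed poset $\p_0$. By Lemma 4.5, $\p_0$ begins a $\mu$-tower of height $1$ in which $\W_0$ is $\omega_2$-complete. Use $\GS(\omega_2,\omega_1)$ to get the remaining objects fixed in Section 5. By Lemma 5.5, the two ideals $\J_\sigma$ are $\sigma$-ideals in $M$, so by Lemma 5.2 each has at least two obstructions. As there are at most three indices, they have an obstruction in common. This contradicts Corollary 6.3.
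\end{proof}

We have not determined the exact consistency strength of these results. We also leave open the following two questions.

\begin{question}
Is Theorem 7.2(b) consistent with \textsf{GCH}?
\end{question}

\begin{question}
How far beyond the first inaccessible cardinal can Theorem 2.8(b) be extended in \textsf{ZFC}?
\end{question}

\end{document}
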